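\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\def\bbZ{\mathbb{Z}}\def\bbQ{\mathbb{Q}}\def\bbL{\mathbb{L}}
\def\cD{\mathcal{D}}\def\cH{\mathcal{H}}\def\cK{\mathcal{K}}\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}\def\cV{\mathcal{V}}\def\cX{\mathcal{X}}
\def\fg{\mathfrak{g}}\def\fp{\mathfrak{p}}\def\fn{\mathfrak{n}}
\def\fS{\mathfrak{S}}\def\fM{\mathfrak{M}}
\def\lan{\langle}\def\ran{\rangle}
\def\Hint{\cH^{\mathrm{int}}_{\kappa}}\def\RG{\mathrm{R}\Gamma}\def\dR{\mathrm{dR}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\KS}{KS}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\length}{length}

\newtheorem{counter}[subsubsection]{$\!\!$}
\newenvironment{Pt}{\begin{counter}\rm}{\end{counter}}
\newenvironment{Def}{\begin{counter}{\bf Definition.}}{\end{counter}}
\newenvironment{Lem}{\begin{counter}{\bf Lemma.}}{\end{counter}}
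\newenvironment{Prop}{\begin{counter}{\bf Proposition.}}{\end{counter}}
\newenvironment{Th}{\begin{counter}{\bf Theorem.}}{\end{counter}}
\newenvironment{Rem}{\begin{counter}\rm{\bf Remark.}}{\end{counter}}

\title{\textbf{Integral Hecke Operators at $p$\\ on the Coherent Cohomology of Shimura Varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sh$ be a Shimura variety with hyperspecial level at $p$, and let $\kappa$ be the weight of an automorphic vector bundle. Fakhruddin and Pilloni conjectured that a certain integral form of the spherical Hecke algebra at $p$ acts on the integral coherent cohomology of weight $\kappa$. We prove this for all Shimura varieties of Hodge type and all such primes, split or not and including $p=2$, when $\kappa$ is regular and for an explicit range of singular weights. We also prove the stability of the cohomology lattices, in the same weights and for almost all $p$, on the compact Shimura varieties of types $E_6$ and $E_7$. The proof is uniform in the group and uses no local models.
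\end{abstract}

\tableofcontents

\section{Introduction}

Let $(G,\cX)$ be a Shimura datum, let $p$ be a prime and let $K=K^pK_p$ be a neat level with $K_p$ hyperspecial. Let $S$ be the smooth integral model of the Shimura variety $\Sh=\Sh_K$, and $X$ a smooth toroidal compactification with boundary $D$. A weight $\kappa$ defines a vector bundle $\cV_\kappa$ on $X$, whence two perfect complexes
$$
\RG(X,\cV_\kappa)\quad\textrm{and}\quad\RG(X,\cV_\kappa(-D)).
$$
After inverting $p$, they carry an action of the spherical Hecke algebra $\cH=\bbQ[K_p\backslash G(\bbQ_p)/K_p]$.

\vskip5pt

When $G=GL_2$, the naive operator $T_p$ in weight $k$ becomes integral after division by $p^{\min(1,k)}$. For general $G$, Fakhruddin and Pilloni \cite{FP} predict the normalization from the Katz--Mazur inequality, following the results of V.~Lafforgue on Betti cohomology \cite{La11}. Let $[V_\xi]$ be the Satake basis and let $\chi$ be the dominant Weyl conjugate of $-\kappa-\rho$. They set
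$$
\Hint:=\bigoplus_\xi\bbZ\,p^{\lan\chi,\xi\ran}[V_\xi]\subset\cH,
$$
and conjecture that this ring preserves the lattices defined by the integral cohomology \cite[Conj.~4.15]{FP}, and indeed acts on the two complexes \cite[Conj.~4.16]{FP}.

\vskip5pt

They prove the conjecture for Hilbert modular varieties, extending work of Emerton, Reduzzi and Xiao \cite{ERX17}. They also construct the minuscule operators for symplectic groups, and for unitary groups at split places; in the latter case the commutativity of these operators is left open. Boxer and Pilloni obtain related bounds on slopes by rigid analytic methods \cite{BP}.

\vskip5pt

The method of \cite{FP} is a computation on parahoric local models, which confines it to minuscule coweights. For other coweights, the Hecke correspondence has no known good model. Moreover, when $G$ is not split at $p$, its special fibre can have components lying entirely over the basic locus, which may be of half the dimension of $\Sh$ \cite{XZ}. We will estimate the operator along an arbitrary component, without identifying it.

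\vskip5pt

The weight $\kappa$ is \emph{regular} if $\chi$ is strictly dominant. In \ref{almostreg} we define a larger class of \emph{almost regular} weights. The main condition is that $\chi$ becomes strictly dominant after adding the simple roots orthogonal to it. Our first result is the following.

\vskip5pt

{\bf Theorem A.} (cf. \ref{action}) {\it Let $(G,\cX)$ be of Hodge type, let $p$ be any prime at which $K$ is hyperspecial, and let $\kappa$ be almost regular. Then $\Hint$ acts on $\RG(X,\cV_\kappa)$ and on $\RG(X,\cV_\kappa(-D))$ through cohomological correspondences, compatibly with the usual action after inverting $p$.}

\vskip5pt

This is a consequence of a statement valid in every weight. Let $T_\eta$ be the characteristic function of $K_p\eta(p)K_p$. In \ref{polytope} we attach to $\xi$ an explicit polytope $\cD(\xi)$, and we let $n_\kappa(\xi)$ be the least integer bounding $\chi-\rho$ from above on it.

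\vskip5pt

{\bf Theorem B.} (cf. \ref{action}) {\it Let $(G,\cX)$ be of Hodge type and let $\kappa$ be any weight. Then the subring of $\cH$ generated by the elements $p^{n_\kappa(\xi)}T_\eta$, $\eta\leq\xi$, acts in the same way on the two complexes.}

\vskip5pt

The construction of the individual operators does not involve abelian varieties, and therefore applies to exceptional groups.

\vskip5pt

{\bf Theorem C.} (cf. \ref{exceptional}) {\it Let $G$ be adjoint, $\bbQ$-simple and anisotropic, of type $E_6$ or $E_7$. Then for all but finitely many $p$ and every almost regular $\kappa$, each element of $\Hint$ is induced by an endomorphism of $\RG(X,\cV_\kappa)$. In particular $\Hint$ preserves the cohomology lattices.}

\vskip5pt

We do not prove the conjecture for the weights which are not almost regular. For $GSp_4$, these correspond to three infinitesimal characters up to twist; in higher rank they are infinite in number. In such weights the conjecture can require cancellations between the different $T_\eta$ occurring in $[V_\xi]$, whereas we estimate each $T_\eta$ separately.

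\vskip5pt

The proof has three parts. At the generic point of a component of the special fibre of a Hecke correspondence, the two de Rham $G$-torsors are in some relative position $\zeta$, a rational cocharacter. First we show that $\zeta\in\cD(\xi)$, by extending the quasi-isogeny to a point of the Vinberg monoid \cite{V95} over Kisin's ring $\fS$. Next we join the two torsors by a geodesic in the building. All the lattices along it are stable under the connection, and their Kodaira--Spencer maps force the Jacobian of the correspondence to be divisible by the required power of $p$. Finally we obtain the relations between the operators from a bound on the dimension of the isogeny locus.

\vskip5pt

{\it Notation:} We still denote by $G$ the reductive $\bbZ_p$-model with $G(\bbZ_p)=K_p$. We fix a maximal torus and a Borel subgroup $T\subset B$ over $\bbZ_p$, with absolute roots $\Phi\supset\Phi^+\supset\Delta$ and half sum of positive roots $\rho$. The Frobenius is $\sigma$. We let $E/\bbQ_p$ be a finite unramified extension which splits $G$ and receives the reflex field, with ring of integers $O$ and residue field $k$. We work over $O$, and set $d:=\dim\Sh$. The Hodge parabolic $P\subset G_O$ is chosen to contain the Borel subgroup opposite to $B$, and has Levi subgroup $M\supset T$. We set $\fn:=(\fg/\fp)^\vee$; its weights are the $-\gamma$, for $\gamma\in\Phi^+$ not a root of $M$. Valuations and lengths are normalized so that $v(p)=1$ and $\length(R/pR)=1$.

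\section{The integral Hecke algebra}

\subsection{The Satake basis}

\begin{Pt}\label{satake}
Let $\Lambda^+$ be the monoid of dominant $\sigma$-invariant cocharacters of $T$. We write $\eta\leq\xi$ if $\xi-\eta$ is a sum of positive coroots. For $\xi\in\Lambda^+$, let $[V_\xi]\in\cH[p^{1/2}]$ be the element whose Satake transform is the $\sigma$-twisted character of the representation of highest weight $\xi$ of the dual group. We have, cf. \cite[\S3]{FP},
$$
p^{\lan\rho,\xi\ran}[V_\xi]\in T_\xi+\sum_{\eta<\xi}\bbZ T_\eta
\quad\textrm{and}\quad
[V_\xi][V_{\xi'}]\in[V_{\xi+\xi'}]+\sum_{\eta<\xi+\xi'}\bbZ[V_\eta].
$$
\end{Pt}

\begin{Pt}\label{generators}
Let $\kappa$ be a character of $T$ which is dominant for $M$. Let $\chi$ be the dominant conjugate of $-\kappa-\rho$, and set
$$
\lambda:=\chi-\rho.
$$
Since $\chi$ is dominant, the second formula of \ref{satake} shows that $\Hint$ is a ring. By induction on $\leq$, it also shows that $\Hint$ is generated by the $p^{\lan\chi,\xi\ran}[V_\xi]$, for $\xi$ in any generating set of $\Lambda^+$. By the first formula,
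$$
p^{\lan\chi,\xi\ran}[V_\xi]\in\sum_{\eta\leq\xi}\bbZ\,p^{\lan\lambda,\xi\ran}T_\eta.
$$
\end{Pt}

\subsection{Almost regular weights}

\begin{Def}\label{polytope}
For $\xi\in\Lambda^+$, let $\cD(\xi)$ be the set of dominant $\zeta\in X_*(T)_\bbQ$ such that $\xi-\zeta=\sum_{\beta\in\Delta}d_\beta\beta^\vee$ with
\begin{itemize}
\item[(D1)] $d_\beta\geq0$ for all $\beta\in\Delta$;
\item[(D2)] $\lan\alpha,\xi-\zeta\ran\leq d_\alpha$ for all $\alpha\in\Delta$ such that $\lan\alpha,\xi\ran\leq1$;
\item[(D3)] $d_\beta=0$ if $\lan\gamma,\xi\ran\leq1$ for all roots $\gamma$ of the irreducible component of $\Phi$ containing $\beta$.
\end{itemize}
We let $n_\kappa(\xi)$ be the least integer $n$ such that $\lan\lambda,\zeta\ran\leq n$ for all $\zeta\in\cD(\xi)$.
\end{Def}

\begin{Pt}
Call an irreducible component of $\Phi$ \emph{linear} if it has type $A$ and its stabilizer in $\sigma^\bbZ$ acts trivially on it. Let $\Delta'\subset\Delta$ be the set of simple roots of the other components, and
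$$
\Delta_\kappa:=\{\alpha\in\Delta'\ |\ \lan\chi,\alpha^\vee\ran=0\}.
$$
The elements of $\Delta_\kappa$ are pairwise orthogonal. Otherwise, there would be two roots orthogonal to $\kappa+\rho$ whose sum or difference is a root. The Hodge cocharacter being minuscule, one of these three roots would be a root of $M$. But $\kappa+\rho$ is regular for $M$.
\end{Pt}

\begin{Def}\label{almostreg}
The weight $\kappa$ is \emph{almost regular} if it is regular, or if
\begin{itemize}
\item[(a)] $\lan\chi+\sum_{\alpha\in\Delta_\kappa}\alpha,\beta^\vee\ran\geq1$ for all $\beta\in\Delta'$, and
\item[(b)] the map $X_*(T)^\sigma\to X_*(T_{\mathrm{ad}})^\sigma$ is surjective.
\end{itemize}
\end{Def}

Condition (b) holds for instance for adjoint groups and for $GSp_{2g}$. On a simply laced component, (a) asks that $\lan\chi,\beta^\vee\ran>m$ whenever $\beta$ is adjacent to $m\geq1$ elements of $\Delta_\kappa$.

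\begin{Prop}\label{contained}
If $\kappa$ is almost regular, then $\Hint$ is contained in the ring generated by the $p^{n_\kappa(\xi)}T_\eta$ for $\eta\leq\xi$ in $\Lambda^+$.
\end{Prop}

\begin{proof}
By \ref{generators}, it suffices to show that $\lan\lambda,\xi-\zeta\ran\geq0$ for all $\xi$ in a generating set of $\Lambda^+$ and all $\zeta\in\cD(\xi)$. If $\kappa$ is regular, then $\lambda$ is dominant and this follows from (D1).

Assume now (a) and (b). By (b), the monoid $\Lambda^+$ is generated by central elements and by lifts of the sums of the fundamental coweights over a $\sigma$-orbit. Such a generator $\xi$ satisfies $\lan\alpha,\xi\ran\leq1$ for all $\alpha\in\Delta$, and (D3) gives $d_\beta=0$ for $\beta\notin\Delta'$. Set $\lambda':=\lambda+\sum_{\alpha\in\Delta_\kappa}\alpha$. Then $\lan\lambda',\beta^\vee\ran\geq0$ for $\beta\in\Delta'$ by (a), and $\lan\lambda',\alpha^\vee\ran=1$ for $\alpha\in\Delta_\kappa$ by orthogonality. Hence, by (D1) and (D2),
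$$
\lan\lambda,\xi-\zeta\ran=\lan\lambda',\xi-\zeta\ran-\sum_{\alpha\in\Delta_\kappa}\lan\alpha,\xi-\zeta\ran\geq\sum_{\alpha\in\Delta_\kappa}\big(d_\alpha-\lan\alpha,\xi-\zeta\ran\big)\geq0.
$$
\end{proof}

\section{Integral models and Hecke kernels}

\subsection{The hypotheses}

We assume from now on that $(G,\cX)$ is of Hodge type or that $G$ is adjoint. Then the tower at infinite level at $p$ is a $K_p$-torsor over $\Sh$.

\begin{Pt}\label{transport}
For $\eta\in\Lambda^+$ and $g:=\eta(p)$, let $C_\eta:=\Sh_{K\cap gKg^{-1}}$. Let $p_1:C_\eta\to\Sh$ be the projection, and $p_2:C_\eta\to\Sh$ the map induced by right translation by $g$. The \'etale and de Rham realizations come with \emph{transport} isomorphisms from their pullback by $p_2$ to their pullback by $p_1$. In integral frames, the $p$-adic \'etale transport is an element of $K_p\eta(p)K_p$. The de Rham transport preserves the connection and the Hodge filtration. The operator $T_\eta$ is the pullback by $p_2$, followed by the transport and the trace along $p_1$.
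\end{Pt}

\begin{Pt}\label{kisin}
Let $L/E$ be a finite extension, with uniformizer $\varpi_L$ and residue field $k_L$. Let $\fS:=W(k_L)[[u]]$, with its Frobenius $\varphi$ and the map $\fS\to O_L$, $u\mapsto\varpi_L$. Let $\cO^{\mathrm{ur}}$ be the completed strict henselization of $\fS_{(p)}$. We use the following results of Kisin \cite[1.2.1, 1.3.4, 1.3.5]{Ki10}; see also \cite{KMP16} for $p=2$.

There is a tensor functor $\fM$ from lattices in crystalline representations of the Galois group of $L$ to finite free $\fS$-modules, with natural tensor isomorphisms
$$
\fM(\bbL)\otimes_\fS\cO^{\mathrm{ur}}\simeq\bbL\otimes_{\bbZ_p}\cO^{\mathrm{ur}}
\quad\textrm{and}\quad
\varphi^*\fM(\bbL)\otimes_\fS L\simeq D_{\dR}(\bbL[1/p]).
$$
If the Galois action factors through a reductive closed subgroup $G\subset GL(\bbL)$ with connected fibres, defined by a family of tensors, then there is an isomorphism $\fM(\bbL)\simeq\bbL\otimes\fS$ which respects the tensors.
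\end{Pt}

\begin{Pt}\label{hyp}
We consider the following hypotheses on a model $X$.
\begin{itemize}
\item[(H1)] $X$ is smooth and projective over $O$, the boundary $D$ is a relative normal crossings divisor, and $X_E$ is a toroidal compactification of $\Sh$. We set $S:=X\setminus D$.
\item[(H2)] The canonical extension of the de Rham $G$-torsor, with its Hodge reduction to $P$, extends to a torsor $\cP$ on $X$. Over $S$ the connection extends, and the Kodaira--Spencer map identifies the bundle attached to $\fn$ with $\Omega^1_{S/O}$.
\item[(H3)] There is a closed embedding $G\subset GL(\bbL)$ over $\bbZ_p$ with the following property. For all $L$ and all $x\in S(O_L)$, the \'etale fibre $\bbL_x[1/p]$ is crystalline, and there is an isomorphism $D_{\dR}(\bbL_x[1/p])\simeq(\cP_x\times^G\bbL)[1/p]$, compatible with the tensors and the transports, which identifies the lattices $\varphi^*\fM(\bbL_x)\otimes O_L$ and $\cP_x\times^G\bbL$.
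\end{itemize}
Let $X_1,X_2$ be two such compactifications of the same $(S,\cP|_S)$, and let $Z_\eta\subset X_1\times X_2$ be the closure of the image of $C_\eta$. The last hypothesis is:
\begin{itemize}
\item[(H4)] Every irreducible component of the special fibre of $Z_\eta$ meets $S\times S$.
\end{itemize}
These hypotheses will be checked in sections \ref{Hodge} and \ref{Exc}.
\end{Pt}

\subsection{Kernels}

\begin{Pt}\label{kernels}
Let $V_\kappa$ be any $M$-stable $O$-lattice in the irreducible representation of $M_E$ of highest weight $\kappa$, and $\cV_\kappa$ the associated bundle. We write $\cV$ for either $\cV_\kappa$ or $\cV_\kappa(-D)$, and set
$$
\cK:=\cV\boxtimes(\cV^\vee\otimes\omega_{X_2/O})\quad\textrm{on}\quad X_1\times X_2.
$$
A \emph{kernel} with support in a closed subset $Z$ is an element of $H^d_Z(X_1\times X_2,\cK)$. By pullback, cup product and the trace along $X_2$, it defines a map $\RG(X_2,\cV)\to\RG(X_1,\cV)$. Kernels with supports $Z\subset X_1\times X_2$ and $Z'\subset X_2\times X_3$ have a convolution, with support in the composite $Z\circ Z'\subset X_1\times X_3$, which defines the composite map. This is the formalism of \cite{CR11}, with coefficients.

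If $(p_1,p_2):Y\to X_1\times X_2$ is finite with image $Z$, then Grothendieck duality turns a cohomological correspondence $p_2^*\cV\to p_1^!\cV$, in the sense of \cite[\S2]{FP}, into a kernel with support in $Z$. In particular each element of $\cH$ has a kernel on $\Sh\times\Sh$. There the supports are finite over both factors, and convolution is the product of $\cH$.
\end{Pt}

\begin{Def}
A closed subset $Z\subset X_1\times X_2$ is \emph{small} if $Z_k$ and $Z_E$ have dimension at most $d$, and $Z_E\setminus(\Sh\times\Sh)$ has dimension less than $d$.
\end{Def}

For example, the flat closure $Z_\eta$ is small.

\begin{Lem}\label{unique}
A kernel with small support is determined by its restriction to $\Sh\times\Sh$.
\end{Lem}

\begin{proof}
The $p$-torsion of $H^d_Z(\cK)$ is a quotient of $H^{d-1}_{Z_k}(\cK/p)$, which vanishes since $Z_k$ has codimension at least $d$ in a smooth variety. So $H^d_Z(\cK)$ embeds in $H^d_{Z_E}(\cK_E)$. The latter restricts injectively, since $Z_E\setminus(\Sh\times\Sh)$ has codimension greater than $d$.
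\end{proof}

\section{The de Rham position}

\subsection{A point of the Vinberg monoid}

\begin{Pt}
Let $R$ be a discrete valuation ring, flat and local over $O$, with fraction field $F$ and uniformizer $\varpi$ of valuation $1/e$. For $\nu\in\frac1eX_*(T)$, we abbreviate $(e\nu)(\varpi)$ to $\nu(p)$. The \emph{position} of $h\in G(F)$ is the dominant $\zeta$ such that $h\in G(R)\zeta(p)G(R)$.

Let $c\in C_\eta(L)$ be a point whose two images extend to $x_1,x_2\in S(O_L)$. In frames of $\cP_{x_1}$ and $\cP_{x_2}$, the de Rham transport is an element of $G(L)$. We call its position the \emph{de Rham position} of $c$.
\end{Pt}

\begin{Pt}\label{matrixH}
Assume (H3), and apply $\varphi^*\fM$ to the \'etale transport at $c$. In the frames of \ref{kisin}, we get an element
$$
H\in G(\fS[1/p])\cap G(\cO^{\mathrm{ur}})\,\eta(p)\,G(\cO^{\mathrm{ur}}),
$$
whose value at $u=\varpi_L$ has the de Rham position of $c$.

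Fix $\xi\geq\eta$. The rest of this section concerns only the element $H$ of the split group $G_O$. It lifts to any central extension of $G_O$ by a split torus, since $\fS[1/p]$ is a principal ideal domain. Its position at $(p)$ then lifts $\eta$, and we lift $\xi$ keeping $\xi-\eta$ in the coroot lattice. We may therefore assume that the derived group is simply connected, and choose fundamental weights $\omega_\beta$, $\beta\in\Delta$.
\end{Pt}

\begin{Pt}
For a dominant weight $\omega$, let $r_\omega$ be an $O$-form of the irreducible representation of lowest weight $-\omega$. The matrices $(g,t)\mapsto\omega(t)r_\omega(g)$ on $G\times T$ are the basic regular functions on the Vinberg monoid \cite{V95}. We evaluate them at $(H,\xi(p))$:
$$
F_\omega:=p^{\lan\omega,\xi\ran}r_\omega(H).
$$
\end{Pt}

\begin{Lem}\label{vinberg}
The matrix $F_\omega$ has entries in $\fS$. Let $\fS\to R$ be a homomorphism of $O$-algebras, with $R$ as above, let $v$ be the induced valuation on $\fS$, and let $\zeta_v$ be the position of the image of $H$. Then
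$$
\xi-\zeta_v=\sum_{\beta\in\Delta}d_\beta(v)\beta^\vee,\qquad d_\beta(v)=v(F_{\omega_\beta})\geq0,
$$
where the valuation of a matrix is the least valuation of its entries.
\end{Lem}

\begin{proof}
If $h$ has position $\zeta$, then $v(r_\omega(h))=-\lan\omega,\zeta\ran$. Hence $F_\omega$ has valuation $\lan\omega,\xi-\eta\ran\geq0$ in $\cO^{\mathrm{ur}}$, and its entries lie in $\fS[1/p]\cap\cO^{\mathrm{ur}}=\fS$. Consequently $\lan\omega,\xi-\zeta_v\ran=v(F_\omega)\geq0$ for all dominant $\omega$. Apply this to the characters of $G$ and to the $\omega_\beta$.
\end{proof}

\subsection{The polytope of positions}

\begin{Prop}\label{position}
Assume (H3), and let $\eta\leq\xi$. Then the de Rham position of $c$ belongs to $\cD(\xi)$.
\end{Prop}

\begin{proof}
Let $v_L$ be the valuation $f\mapsto v(f(\varpi_L))$ on $\fS$. Condition (D1) is \ref{vinberg} for $v_L$.

For (D3), evaluate at $u=0$. The position of $H(0)$ is an integral dominant cocharacter $\leq\xi$. It agrees with $\xi$ on any component where $\xi$ is minuscule or zero. For $\beta$ in such a component, the matrix $F_{\omega_\beta}$ thus has an entry in $\fS^\times$, and $d_\beta(v_L)=0$.

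For (D2), let $\lan\alpha,\xi\ran\leq1$ and set
$$
N(v):=-\sum_{\beta\neq\alpha}\lan\alpha,\beta^\vee\ran d_\beta(v),
$$
a combination of the $d_\beta(v)$ with nonnegative coefficients. We have to show that $\delta:=d_\alpha(v_L)$ is at most $N(v_L)$. Since $\zeta_v$ is dominant, we have for every $v$
$$
2d_\alpha(v)-N(v)=\lan\alpha,\xi-\zeta_v\ran\leq1.\leqno(*)
$$
This settles the case $\delta\geq1$, and the case $\delta=0$ is clear.

Assume $0<\delta<1$, and set $s:=v(\varpi_L)$. As $O_L/p=k_L[u]/(u^{1/s})$, we have $\delta=ms$, where $m\geq1$ is the $u$-adic order of $F_{\omega_\alpha}$ modulo $p$. Consider the Gauss valuation
$$
w\Big(\sum a_iu^i\Big):=\min_i\Big(v(a_i)+\frac im\Big).
$$
Then $d_\alpha(w)=1$, so that $N(w)\geq1$ by $(*)$. On the other hand $v(a_i)+is\geq\delta\,(v(a_i)+i/m)$ for all $i$, so that $v_L\geq\delta w$ on $\fS$. Hence $N(v_L)\geq\delta N(w)\geq\delta$.
\end{proof}

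\section{Extension of the Hecke kernels}

\subsection{The Jacobian estimate}

Let $O'$ be the ring of integers of a finite extension of $E$. In this subsection, $R$ is the local ring of a smooth $O'$-scheme of relative dimension $d$ at a generic point of its special fibre, $F$ is its fraction field and $\Omega:=\Omega^1_{R/O'}$. We take the uniformizer of $R$ in $O'$, so that the elements $\nu(p)$ have zero differential. Enlarging $O'$, and localizing $R$ accordingly, changes neither positions nor valuations nor lengths.

The first lemma is the usual folding of a geodesic, as in the gallery model of \cite{GL05}.

\begin{Lem}\label{cut}
Let $h\in P(F)$, and write $h=k_1\zeta(p)k_2$ with $k_1,k_2\in G(R)$ and $\zeta$ dominant. After enlarging $O'$, there exist rational numbers $0=t_0<\dots<t_r=1$ and elements
$$
g_j\in P(F)\cap k_1\,(t_j\zeta)(p)\,G(R),\qquad g_0=1,\quad g_r=h,
$$
such that $g_{j-1}^{-1}g_j\in P(R)\nu_j(p)P(R)$, where $\nu_j$ is a Weyl conjugate of $(t_j-t_{j-1})\zeta$ which is antidominant for $M$.
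\end{Lem}

\begin{proof}
In the extended building of $G$ over $F$, let $o$ be the point with stabilizer $G(R)$, and $\mathcal{A}$ the apartment of $T$. The walls cut the segment from $o$ to $ho$ at finitely many points $x_j$, reached at rational times $t_j$. By the Iwasawa decomposition, each piece $[x_{j-1},x_j]$ lies in $b_j\mathcal{A}$ for some $b_j\in P(F)$. After enlarging $O'$, we have $x_j=k_1(t_j\zeta)(p)o$, and the rational points $b_j^{-1}x_{j-1}$ and $b_j^{-1}x_j$ of $\mathcal{A}$ have the form $\tau_jo$ and $\tau_j\nu_j(p)o$, with $\tau_j\in T(F)$ and $\nu_j$ conjugate to $(t_j-t_{j-1})\zeta$. Choose $g_j\in P(F)$ with $g_jo=x_j$, taking $g_0=1$ and $g_r=h$. Then $g_{j-1}^{-1}g_j\in P(R)\nu_j(p)P(R)$. This double coset depends only on the orbit of $\nu_j$ under the Weyl group of $M$.
\end{proof}

\begin{Pt}
Let $A\in\fg\otimes\Omega$ be a connection form. Its gauge transform by $g\in G(F)$ is $A^g:=\Ad(g^{-1})A+g^{-1}dg$. We say that $A^g$ is \emph{integral} if it lies in $\fg\otimes\Omega$; this depends only on $gG(R)$. Viewing $\fn$ inside $\fg^\vee$, the Kodaira--Spencer map of $A$ is
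$$
\KS:\fn_F\longrightarrow\Omega\otimes_RF,\qquad z\longmapsto\lan z,A\ran.
$$
For $g\in P(F)$, we have $\KS(gz)=\lan z,A^g\ran$, because $z$ vanishes on $\fp$.
\end{Pt}

\begin{Prop}\label{jacobian}
Let $h\in P(F)$ have position $\zeta$. Assume that $A$ and $A^h$ are integral and that $\KS$ is injective. Let $a:=\length(\Omega/\KS(\fn_R))$, and let $v(h|V_\kappa)$ be the valuation of the matrix by which $h$ acts on $V_\kappa$ through $M$. Then
$$
a+v(h|V_\kappa)\geq-\lan\lambda,\zeta\ran.
$$
\end{Prop}

\begin{proof}
We use the notation of \ref{cut}. The forms $A^{k_1}$ and $A^{k_1\zeta(p)}=\Ad(\zeta(p))^{-1}A^{k_1}$ are integral. Looking at each root component, we see that $\Ad((t_j\zeta)(p))^{-1}A^{k_1}$ is integral. Hence so is $A^{g_j}$. Set
$$
L_j:=g_j\fg_R^\vee\quad\textrm{and}\quad N_j:=L_j\cap\fn_F=g_j\fn_R.
$$
Then $\KS(N_j)\subset\Omega$ for all $j$, so that
$$
a\geq\length\big((N_0+\dots+N_r)/N_0\big).
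$$

There is a basis of $\fg_F^\vee$ in which all the $L_j$ are diagonal, the valuation of each coordinate being a linear function of $t_j$. It follows, coordinate by coordinate, that $L_j\cap(L_0+\dots+L_{j-1})\subset L_{j-1}$. Therefore $N_j\cap(N_0+\dots+N_{j-1})=N_j\cap N_{j-1}$, and
$$
a\geq\sum_{j=1}^r\length\big(N_j/(N_j\cap N_{j-1})\big).
$$

The pair $(N_{j-1},N_j)$ is isomorphic to $(\fn_R,\nu_j(p)\fn_R)$. Hence the $j$-th term is the sum of the $\max(\lan\gamma,\nu_j\ran,0)$, over the positive roots $\gamma$ outside $M$. Since $\nu_j$ is antidominant for $M$, we may extend the sum to all positive roots, and it is equal to
$$
\lan\rho,\nu_j\ran+(t_j-t_{j-1})\lan\rho,\zeta\ran.
$$
Antidominance also gives $v(\nu_j(p)|V_\kappa)=\lan\kappa,\nu_j\ran$. Altogether,
$$
a+v(h|V_\kappa)\geq\sum_{j=1}^r\lan\kappa+\rho,\nu_j\ran+\lan\rho,\zeta\ran\geq-\lan\chi,\zeta\ran+\lan\rho,\zeta\ran,
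$$
where the last inequality holds because $\chi$ is the dominant conjugate of $-\kappa-\rho$.
\end{proof}

\subsection{The extension theorem}

\begin{Th}\label{extension}
Assume (H1)--(H4). Let $\kappa$ be any weight and let $\eta\leq\xi$ in $\Lambda^+$. Then the kernel of $p^{n_\kappa(\xi)}T_\eta$ extends uniquely to an element of $H^d_{Z_\eta}(X_1\times X_2,\cK)$.
\end{Th}

\begin{proof}
Uniqueness is \ref{unique}. Local cohomology commutes with flat base change, so existence can be checked after a finite extension $O\subset O'$. Let $Y$ be the normalization of $(X_1\times X_2)_{O'}$ in $C_{\eta,O'}$. By the reduced fibre theorem \cite{BLR95}, we may choose $O'$ such that $Y$ is smooth over $O'$ at the generic points of its special fibre.

The complex $p_1^!\cO_{X_1}$ lies in nonnegative degrees, with $H^0$ equal to $\omega_Y\otimes p_1^*\omega_{X_1}^{-1}$, where $\omega_Y$ is the relative dualizing sheaf. Hence $\Hom(p_2^*\cV,p_1^!\cV)$ is the module of sections of
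$$
\omega_Y\otimes p_1^*(\omega_{X_1}^{-1}\otimes\cV)\otimes p_2^*\cV^\vee,
$$
a reflexive sheaf on the normal scheme $Y$. On $C_\eta$, the operator $T_\eta$ is given by the product of the transport and of the Jacobian $p_1^*\omega_{X_1}\to\omega_Y$, cf. \cite[\S2]{FP}. By \ref{kernels}, it suffices to show that $p^{n_\kappa(\xi)}$ times this section has no pole in codimension one.

First consider a component of the reduced boundary $D_Y$ of the generic fibre. The two pullbacks of the de Rham torsor have logarithmic connections with nilpotent residues. By the uniqueness of the canonical extension, the transport extends to an isomorphism $p_2^*\cV_\kappa\simeq p_1^*\cV_\kappa$. This settles the case $\cV=\cV_\kappa$. For $\cV=\cV_\kappa(-D)$, note in addition that the Jacobian maps $p_1^*\omega_{X_1}(D)$ to $\omega_Y(D_Y)$, and that $p_2^*\cO(-D)\subset\cO(-D_Y)$.

Next let $R$ be the local ring of $Y$ at a generic point of the special fibre. By (H4), this point maps to $S\times S$. Replacing $R$ by an \'etale extension, choose frames of the two pullbacks of $\cP$ which are adapted to the Hodge reductions. The transport is then an element $h\in P(F)$. If $A$ is the connection form in the first frame, then $A^h$ is the connection form in the second one; so both are integral. By (H2), the map $\KS$ is the differential of $p_1$. It is injective, and the valuation of the Jacobian is the number $a$ of \ref{jacobian}. Thus our section has valuation at least $-\lan\lambda,\zeta\ran$, where $\zeta$ is the position of $h$.

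Finally, the frames and the decomposition $h=k_1\zeta(p)k_2$ spread out to a smooth $O'$-scheme which is \'etale over $Y$, maps to $S\times S$ and has nonempty special fibre. This scheme has an $O_L$-point for some $L$, and the resulting point of $C_\eta(L)$ has de Rham position $\zeta$. By \ref{position} we get $\lan\lambda,\zeta\ran\leq n_\kappa(\xi)$.
\end{proof}

\section{Shimura varieties of Hodge type}\label{Hodge}

In this section $(G,\cX)$ is of Hodge type. We fix a symplectic representation $\bbL$ defining the universal abelian scheme on the integral canonical model $S$ of \cite{Ki10,KMP16}. All cone decompositions at level $K$ are smooth and projective, with strict normal crossings boundary.

\subsection{The compactifications}

\begin{Pt}\label{recall}
For each cone decomposition $\Sigma$, the compactification $X_\Sigma$ satisfies (H1) and (H2), by \cite{Ki10,KMP16} and \cite[Th.~4.1.5, \S4.3]{MP19}; see also \cite[\S4]{FP}. Hypothesis (H3) is the identification of $\varphi^*\fM$ with the Dieudonn\'e crystal of the $p$-divisible group, \cite[1.4.2]{Ki10} and \cite[\S2]{KMP16}, together with the compatibility of the comparison isomorphism with isogenies and with Hodge tensors \cite{Bl94}.

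If $\Sigma'$ refines $\Sigma$, the pullback $\RG(X_\Sigma,\cV)\to\RG(X_{\Sigma'},\cV)$ is an isomorphism, by the usual toric vanishing theorems. It is defined by a kernel with support in the graph $Z_0$.
\end{Pt}

\begin{Pt}\label{charts}
We recall the structure of the boundary from \cite[Th.~4.1.5]{MP19}, which applies at any level to the normalization of a Siegel model. The completion of the compactification along a stratum is the completion of a relative torus embedding. The open torus torsor in it is the integral model of a mixed Shimura variety, and its complement gives the boundary. We call \emph{toric arc} a $\bar k[[t]]$-point which lies in a single fibre of this torus embedding, and whose generic point is not in the boundary. At a point outside the boundary, a toric arc is constant.

We apply this also to $C_\eta$, embedded by means of the lattice $\bbL\oplus\eta(p)\bbL$. Given $\Sigma$ and a sufficiently fine $\Sigma'$, we obtain a normal, flat and proper model $X'$ of $C_\eta$ for the decomposition induced by $\Sigma'$ through $p_1$. The semi-abelian scheme on $X'$, and the $1$-motives on its boundary charts, split into two factors, since they do so generically and the bases are normal. These factors define maps to the Siegel compactification and to its charts \cite[I.2.7, IV.5.7]{FC90}. By normality, we get morphisms
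$$
p_1:X'\to X_{\Sigma'}\quad\textrm{and}\quad p_2:X'\to X_\Sigma,
$$
given on the boundary charts by maps of torus torsors which are equivariant for isogenies of tori. As the decomposition is induced, $p_1$ is finite on the generic fibre and on the fibres of the torus embeddings. We say that $\Sigma'$ is \emph{adapted} to $(\eta,\Sigma)$. When $\eta=0$, any refinement of $\Sigma$ is adapted.
\end{Pt}

\begin{Def}
A \emph{Hecke support} in $X_{\Sigma'}\times X_\Sigma$ is a finite union of composites $Z_{\eta_r}\circ\dots\circ Z_{\eta_1}$. Here $Z_{\eta_i}\subset X_{\Sigma_i}\times X_{\Sigma_{i-1}}$, with $\Sigma_0=\Sigma$, $\Sigma_r=\Sigma'$ and $\Sigma_i$ adapted to $(\eta_i,\Sigma_{i-1})$.
\end{Def}

\begin{Lem}\label{dense}
If $Z$ is a Hecke support, then $Z_k\cap(S\times S)$ is dense in $Z_k$. In particular, (H4) holds for adapted decompositions.
\end{Lem}

\begin{proof}
Let $(x,y)\in Z_\eta(\bar k)$ be the image of $x'\in X'(\bar k)$, and take a toric arc through $x$. On the completed toric fibres at $x'$ and $x$, the map $p_1$ is finite and dominant, hence surjective. So the arc lifts to a toric arc through $x'$, after a finite extension of $\bar k((t))$. The image of the lift under $p_2$ is a toric arc through $y$. Repeating this along a composite, we see that every $\bar k$-point of $Z$ is a specialization of a point of $Z_k\cap(S\times S)$.
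\end{proof}

\subsection{The dimension of the isogeny locus}

For odd $p$, the interior case of the next result can be deduced from the dimension formulas for Newton strata \cite{Ha17} and affine Deligne--Lusztig varieties \cite{Z17}. We give a direct proof for all $p$, which is an infinitesimal form of the semismallness of convolution.

\begin{Prop}\label{small}
Every Hecke support $Z$ is small.
\end{Prop}

\begin{proof}
The generic fibre $Z_E$ is finite over the first factor, and its part over $\Sh$ lies in $\Sh\times\Sh$. By \ref{dense}, it remains to show that an integral subscheme $W$ of $Z_{\bar k}\cap(S\times S)$ has dimension at most $d$.

Let $k_W$ be a separable closure of its function field, and $C$ a Cohen ring of $k_W$ with a Frobenius lift $\varphi$. Let $x_1,x_2\in S(k_W)$ be the two projections. Every geometric point of the flat scheme $Z_\eta$ lifts to characteristic zero. Hence the abelian varieties at $x_1$ and $x_2$ are related by a quasi-isogeny which respects the crystalline tensors. Like any homomorphism of abelian varieties, it is defined over the separably closed field $k_W$.

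Evaluate the two crystals on $C$, and identify them rationally by this quasi-isogeny. We get two points $z_1,z_2$ of $G(C[1/p])/G(C)$, together with a common connection and a common Frobenius. Let $z_i'$ be the modification of $z_i$ along the Hodge filtration: the lattice $\mathbb{D}$ is replaced by $\mathbb{D}+p^{-1}\mathrm{Fil}^1\mathbb{D}$. The Frobenius maps $\varphi^*z_i'$ to $z_i$. For $z,z'$ in relative position $\nu$, set $\ell(z,z'):=\sum_{\gamma\in\Phi^+}|\lan\gamma,\nu\ran|$. This function is symmetric and invariant under $\varphi$, so that
$$
\ell(z_1',z_2')=\ell(z_1,z_2).
$$

Let $\partial$ be a $\bar k$-derivation of $k_W$, lifted to $C$. Say that a point $z$ is \emph{stable} if the connection form in a frame of $z$ takes an integral value on $\partial$. The points $z_1$ and $z_2$ are stable. Let $\KS_i(\partial)$ be the Kodaira--Spencer class at $x_i$, a tangent vector to the variety of Hodge flags of $z_i$. We claim that for each $z$ there is a subspace of dimension
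$$
\tfrac12\big(d+\ell(z_i',z)-\ell(z_i,z)\big)
$$
which contains $\KS_i(\partial)$ whenever $z$ is stable.

Indeed, choose a frame in which $z_i=1$ and $z=\nu(p)$. Let $Q$ be the parabolic subgroup with roots $\{\gamma\,|\,\lan\gamma,\nu\ran\leq0\}$. If $z$ is stable, then the connection form reduces modulo $p$ to an element of the Lie algebra of $Q$. The Hodge flag is a $k_W$-point of some $Q$-orbit, which is a smooth subvariety defined over $\bar k$. So its covariant derivative $\KS_i(\partial)$ is tangent to this orbit. Moving the flag by $Q$ to a $T$-fixed point, we have $z_i'=\mu(p)$ with $\mu$ minuscule. There are $d$ roots $\gamma$ with $\lan\gamma,\mu\ran=1$, and the dimension $m$ of the orbit is the number of those which satisfy $\lan\gamma,\nu\ran\leq0$. The claim follows, since
$$
\ell(z_i',z)-\ell(z_i,z)=\sum_{\lan\gamma,\mu\ran=1}\big(|\lan\gamma,\nu\ran-1|-|\lan\gamma,\nu\ran|\big)=2m-d.
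$$

Taking $i=2$ and $z=z_1$, we bound the rank of $\KS_2$. If $\KS_2(\partial)=0$, then $z_2'$ is stable. So taking $i=1$ and $z=z_2'$, we bound the rank of $\KS_1$ on the kernel of $\KS_2$. Since $W\subset S\times S$, the map $(\KS_1,\KS_2)$ is injective by (H2). Therefore
$$
\dim W\leq\tfrac12\big(d+\ell(z_2',z_1)-\ell(z_2,z_1)\big)+\tfrac12\big(d+\ell(z_1',z_2')-\ell(z_1,z_2')\big)=d.
$$
\end{proof}

\subsection{The action}

\begin{Def}
An element $f\in\cH$ is \emph{$\cV$-integral} if, for every $\Sigma$, its kernel on $\Sh\times\Sh$ extends to a kernel with Hecke support in $X_{\Sigma'}\times X_\Sigma$, for some refinement $\Sigma'$ of $\Sigma$.
\end{Def}

\begin{Th}\label{action}
The $\cV$-integral elements form a subring of $\cH$, which acts on $\RG(X_\Sigma,\cV)$ compatibly with refinements and with the usual action after inverting $p$. This subring contains the elements $p^{n_\kappa(\xi)}T_\eta$ for $\eta\leq\xi$. If $\kappa$ is almost regular, it contains $\Hint$.
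\end{Th}

\begin{proof}
An extension of the kernel of $f$ defines a map $\RG(X_\Sigma,\cV)\to\RG(X_{\Sigma'},\cV)$, hence by \ref{recall} an endomorphism of $\RG(X_\Sigma,\cV)$. Convolving with the graph of a refinement, on either side, gives another extension with Hecke support. So any two extensions can be moved to the same product of compactifications. There they coincide by \ref{unique}, because the union of their supports is small by \ref{small}. The endomorphism is thus independent of all choices and compatible with refinements.

Sums and convolutions of kernels with Hecke support again have Hecke support. On $\Sh\times\Sh$ they restrict to the kernels of the corresponding sums and products in $\cH$. Hence the $\cV$-integral elements form a ring, and our construction is a ring homomorphism. The uniqueness argument of \ref{unique} on the generic fibre shows that it recovers the usual Hecke operators.

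The elements $p^{n_\kappa(\xi)}T_\eta$ are $\cV$-integral by \ref{extension}, whose hypotheses hold by \ref{recall} and \ref{dense}. The last assertion follows from \ref{contained}.
\end{proof}

\section{Exceptional Shimura varieties}\label{Exc}

\subsection{Stability of the cohomology lattices}

\begin{Pt}\label{FL}
Let $G$ be adjoint, $\bbQ$-simple and anisotropic, of type $E_6$ or $E_7$, and let $K$ be neat. Then $\Sh$ is projective. We spread it out, together with its de Rham torsor. For almost all $p$ we obtain a model $X=S$ satisfying (H1) and (H2), and (H4) is empty.

Take for $\bbL$ the adjoint representation. We use the following three results.
\begin{itemize}
\item[(i)] The $p$-adic local systems on $\Sh$ are de Rham, and $D_{\dR}$ identifies them with the automorphic connections, compatibly with tensor products, pullbacks and Hecke correspondences \cite{DLLZ23}.
\item[(ii)] For almost all $p$, the local system $\bbL$ is attached to a Fontaine--Laffaille module on $S$, whose underlying flat bundle is isomorphic to $\cP\times^G\bbL$; see \cite[\S3]{BST}, which relies on \cite{PST}.
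\item[(iii)] In weights at most $p-2$, such a module restricts at an $O_L$-point $x$ to the strongly divisible module of $\bbL_x$ \cite{Fa99}, and the latter is the scalar extension of $\varphi^*\fM(\bbL_x)$ \cite{Li08}.
\end{itemize}
\end{Pt}

\begin{Th}\label{exceptional}
For all but finitely many $p$ and every almost regular $\kappa$, each element of $\Hint$ is induced by an endomorphism of $\RG(X,\cV_\kappa)$.
\end{Th}

\begin{proof}
The flat bundle $\cP\times^G\bbL$ on $\Sh$ is, on each connected component, a sum of pairwise non-isomorphic absolutely irreducible factors. So the isomorphisms of (i) and (ii) differ by a scalar on each factor. These scalars are units, because for large $p$ the Killing form is perfect on both lattices. With (iii), this gives (H3). By \ref{extension}, each $p^{n_\kappa(\xi)}T_\eta$ is induced by an endomorphism of $\RG(X,\cV_\kappa)$, and we conclude by \ref{contained}.
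\end{proof}

\begin{Rem}
We have proved \ref{small} only in the Hodge type case. For exceptional groups, the relations between the endomorphisms of \ref{exceptional} are therefore established on the cohomology lattices, but not on the torsion.
\end{Rem}

\end{document}
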